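\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.15in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\pp}{\tfrac{\pi}{2}}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}

\title{A proof of Jones' conjecture by hand}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove without computer assistance that Wright's equation
$y'(t)=-\alpha y(t-1)[1+y(t)]$ has exactly one slowly oscillating periodic
orbit for each $\alpha>\pp$, and none for $0<\alpha\le\pp$. An integral
identity places all such orbits on one curve parametrized by amplitude. A
Fourier estimate at small amplitude and a maximum principle at large amplitude
show that $\alpha$ increases along this curve.
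\end{abstract}

\begin{center}
{\bf\small Key words.} {\small Wright's Equation $\cdot$ Jones' Conjecture
$\cdot$ Slow Oscillation $\cdot$ Global Bifurcation}
\end{center}
\tableofcontents

\section{Introduction}

A basic model of delayed negative feedback is Wright's equation
\begin{equation}\label{eq:Wright}
y'(t)=-\alpha\,y(t-1)[1+y(t)],\qquad \alpha>0 .
\end{equation}
A periodic solution is a \emph{slowly oscillating periodic solution (SOPS)} if
one period consists of an interval of positivity and an interval of negativity,
each at least as long as the delay. Jones \cite{Jones} showed in 1962 that a
SOPS exists whenever $\alpha>\pp$. The proof of his conjecture that it is
unique was completed by Jaquette \cite{Jaq}.

\begin{theorem}[Jones' conjecture]\label{thm:Jones}
For each $\alpha>\pp$, equation \eqref{eq:Wright} has exactly one SOPS up to
time translation.
\end{theorem}

The proof in \cite{Jaq} has three parts. Xie \cite{Xie} treated
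$\alpha\ge5.67$ by asymptotic estimates. The ranges $[1.9,6]$ and $(\pp,1.9]$
were treated in \cite{JLM} and \cite{Jaq} by exhaustive searches in interval
arithmetic. More recently L\'opez-Nieto \cite{LN} proved, for general monotone
delayed feedback, that branches of periodic orbits are parametrized by
amplitude. This excludes isolas, but not folds. The known proof that the branch
has no folds combines \cite{Xie} with three computer-assisted works
\cite{Les,BJ,JLM}.

We prove the following statement directly, using none of these results on
uniqueness, isolas or folds.

\begin{theorem}\label{thm:branch}
Up to time translation, the SOPS of \eqref{eq:Wright} for all $\alpha>0$ form
a single $C^1$ curve, parametrized by $M=\max\log(1+y)$ in an interval
$(0,M^*)$. On this curve $d\alpha/dM>0$, and $\alpha\to\pp$ as $M\to0$.
\end{theorem}

In particular there is no SOPS for $\alpha\le\pp$. By the analytic reduction in
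\cite{BCKN}, this also yields Wright's conjecture, whose proof was completed
with computer assistance in \cite{BJ}.

Besides Jones' existence theorem, we quote two classical results.
\begin{itemize}
\item (Wright \cite{Wright}) If $\alpha\le\frac32$, every solution of
\eqref{eq:Wright} with $y>-1$ tends to zero.
\item (Hopf bifurcation \cite{CMP}, \cite[Chapter 11]{HVL}) The small nonzero
periodic solutions with $\alpha$ near $\pp$ and period near $4$ form, up to
translation, one connected arc of SOPS.
\end{itemize}

\section{Outline of Proof}

In Section \ref{sec:branch} we show that a certain Wronskian of the linearized
problem has no zeros. It follows that all SOPS lie on one branch parametrized
by $M$, and that they grow in a nested way. These conclusions are a special
case of the results of \cite{LN}. We replace the Floquet theory used there by
one integration, which is an averaged form of the zero counting in \cite{MP}.

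It then remains to exclude $d\alpha/dM=0$. In Section \ref{sec:small} we do so
until the first Fourier coefficient of $\log(1+y)$ reaches modulus $3^{-1/2}$.
The Fourier formulation, and the idea of rescaling by the first coefficient,
come from \cite{Les,BJ}. Our main tool is a real identity between the lowest
modes in which the other modes play a minor role.

In Section \ref{sec:large} we treat all larger solutions at once. At a fold,
the variational equation has a solution that reproduces itself after one
period, modulo time translation. Comparing it with $y/(1+y)$ shows that it must
shrink instead. This is in the spirit of the comparison arguments of
Kaplan--Yorke \cite{KY} and Cao \cite{Cao} and of Xie's multiplier estimates
\cite{Xie}. The a priori bounds follow Wright's method \cite{Wright}.

\subsection{Notation}

Put $x=\log(1+y)$ and $N=e^x$, and rescale time so that the delay is $\alpha$:
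\begin{equation}\label{eq:x}
x'(t)=-y(t-\alpha),\qquad y=e^x-1 .
\end{equation}
We normalize a SOPS of period $P$ so that $x>0$ on $(0,a)$ and $x<0$ on
$(a,P)$, and call these intervals its \emph{humps}. By \eqref{eq:x} both humps
are longer than $\alpha$, and the only zeros of $u:=x'$ in a period are simple
zeros at $\alpha$ and $a+\alpha$. Set
\[
M=x(\alpha),\qquad m=-x(a+\alpha),\qquad y_*=y(a-\alpha).
\]
Integrating \eqref{eq:x} shows that $\int|y|=M+m$ over either hump.

Write $P=2\pi R$, $\omega=\alpha/R$ and $x(t)=X(t/R)$. Then $X$ has period
$2\pi$ and
\begin{equation}\label{eq:X}
X'(\theta)+R\big(e^{X(\theta-\omega)}-1\big)=0 .
\end{equation}
Dots denote variations, never time derivatives.

\section{A Single Branch}\label{sec:branch}

We use the following fact twice. Suppose $w_j'=-\beta_jw_{j+1}$ for $j\ge0$,
where the $\beta_j$ are uniformly bounded and $|w_j|\le C(1+j)$ on bounded
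intervals. Then
\begin{equation}\label{eq:chain}
w_j(t_0)=0\ \text{ for all }j\quad\Longrightarrow\quad w_j\equiv0\ \text{ for all }j ,
\end{equation}
since $n$ integrations produce a factor $|t-t_0|^n/n!$.

Let $(\dot X,\dot R,\dot\omega)$ solve the linearization of \eqref{eq:X} at a
SOPS. With $\theta_j=t/R-j\omega$, the variation of
$x(t-j\alpha)=X(\theta_j)$ is
\[
v_j(t)=\dot X(\theta_j)-\big(\dot Rt/R^2+j\dot\omega\big)X'(\theta_j).
\]
On the functions $u$, $N$ and $G$, a subscript $j$ denotes a delay by
$j\alpha$. Both $(u_j)$ and $(v_j)$ solve $w_j'=-N_{j+1}w_{j+1}$. The Wronskian
$W=u_1v_0-u_0v_1$ has period $P$, and
$W(t-j\alpha)=(u_{j+1}v_j-u_jv_{j+1})(t)$.

\begin{lemma}\label{lem:W}
If $W$ has a zero, then $\dot R=\dot\omega=0$ and $\dot X$ is a multiple of $X'$.
\end{lemma}

\begin{proof}
Define
\[
Q=\frac{v_0}{u_0}-\frac{v_1}{u_1}=\frac{W}{u_0u_1},\qquad
G=\Big(\frac{v_0}{u_0}\Big)'=\frac{N_1W}{u^2}=-\frac{u'}{u}\,Q,
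\qquad\text{so that}\qquad Q'=G-G_1 .
\]
Let $\tau$ range over the two zeros of $u$. The function $Q$ has at most simple
poles at $\tau$ and $\tau+\alpha$, with opposite residues
$\pm v_0(\tau)/u'(\tau)$. If $v_0(\tau)=0$, then $G$ is smooth at $\tau$, and
so $Q(\tau)=0$.

\emph{Step 1: $GG_1\ge0$.} Let $\Omega$ be the circle $\mathbb R/P\mathbb Z$
minus the $\epsilon$-neighborhoods of these four points. By translation
invariance, $\int_\Omega|G|=\int_\Omega|G_1|+o(1)$ as $\epsilon\to0$. The
function $|W|/(u_0u_1)$ has derivative $|G|-\sgn(W)G_1$ almost everywhere. It
equals $-|Q|$ on $(\tau,\tau+\alpha)$ and $|Q|$ elsewhere. Hence
\[
\int_\Omega\big(|G_1|-\sgn(W)G_1\big)
=\sum_{\tau,\pm}\big(|Q(\tau\pm\epsilon)|-|Q(\tau+\alpha\pm\epsilon)|\big)+o(1).
\]
The contribution of $\tau$ tends to $0$ if $v_0(\tau)\ne0$, and to
$-2|Q(\tau+\alpha)|$ if $v_0(\tau)=0$. The integrand is nonnegative, so it
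vanishes. Thus $GG_1\ge0$. Moreover $Q(\tau+\alpha)=0$ whenever $v_0(\tau)=0$.

\emph{Step 2: if $W(t_0)=0$, then $Q(t_0)=G_1(t_0)=0$.} If $u_0u_1\ne0$ at
$t_0$, then $Q=G=0$ and $Q'=-G_1$ there. If $G_1(t_0)$ were nonzero, $G$ would
change sign at $t_0$, contrary to Step 1.

Otherwise $t_0$ is $\tau$ or $\tau+\alpha$, and $v_0(\tau)=0$. Then
$Q(\tau)=Q(\tau+\alpha)=0$ and $Q'(\tau+\alpha)=-G(\tau)$. At $\tau+\alpha$ we
have $u'=0$ and $u''/u<0$, so
\[
G(\tau+\alpha+s)=\frac{u''}{u}(\tau+\alpha)\,G(\tau)\,s^2+O(s^3).
\]
Step 1 forces $G_1(\tau+\alpha)=G(\tau)=0$. Finally
$G(\tau)=-Q'(\tau)=G_1(\tau)-G(\tau)$ gives $G_1(\tau)=0$.

\emph{Step 3.} By Step 2, $W(t_0)=0$ implies $W(t_0-\alpha)=0$. So
$Q(t_0-j\alpha)=0$ for all $j\ge0$, and all the ratios $v_j/u_j$ extend to
$t_0$ with one value $c$. By \eqref{eq:chain}, $v_j\equiv cu_j$. The cases
$j=0$ and $j=1$ give the claim.
\end{proof}

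\begin{proposition}\label{prop:branch}
The normalized SOPS form one $C^1$ curve parametrized by $M\in(0,M^*)$. Its
tangent satisfies $W>0$, and $m$ and $y_*$ increase with $M$. As $M\to0$, we
have $(X,R,\omega)\to(0,1,\pp)$.
\end{proposition}

\begin{proof}
\emph{Step 1: local structure.} Map $(X,R,\omega)$ to the left side of
\eqref{eq:X} together with $X(0)$ and $X(\omega)$. For each $n\ge0$ this is a
$C^1$ Fredholm map of index zero from $C^{n+1}_{2\pi}\times\mathbb R^2$ to
$C^n_{2\pi}\times\mathbb R^2$. At a SOPS, an element of the kernel of its
derivative has $W(\alpha)=0$ and $\dot X(0)=0$, so it vanishes by Lemma
\ref{lem:W}. Slow oscillation is an open condition. Hence the set $\cS$ of
normalized SOPS is a one-dimensional manifold with local coordinate $M$, and
each component is parametrized by an open interval of values of $M$.

For the tangent with $\dot M=1$ we have $W(\alpha)=u(0)>0$, so $W>0$. Thus
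$\dot m=W(a+\alpha)/|u(a)|>0$, and $x(a-\alpha)$ has derivative
$W(a)/|u(a)|>0$ with respect to $M$.

\emph{Step 2: bounds on $\alpha$ and $P$.} By Wright's theorem,
$\alpha>\frac32$. Consider the hump with the larger peak $\mu=\max(M,m)$, and
let it start at $t_0$. Let $L$ be the time $|x|$ takes to fall from $\mu$ to
$\mu/2$. Since $|y|\ge e^{-m}|x|$ and $\int|y|\le2\mu$ on the hump,
$L\le4e^m$. If $L<\alpha$, then $\mu/2=\int_{t_0}^{t_0+L}|y|$ gives
$|y|\ge\mu/(2L)$ on $(t_0+L,t_0+\alpha)$, whence $\alpha-L\le4L$. In either
case $\alpha\le20e^m$.

If $|x|$ decreases on $[t-\alpha,t+\alpha]$, then
$|x(t)|-|x(t+\alpha)|\ge\alpha|y(t)|\ge\min(|x(t)|,0.8)$. This bounds $P$ in
terms of $\alpha$ and $\mu$.

\emph{Step 3: continuation.} Follow a component as $M$ decreases to its
infimum. Then $m$ decreases too, so by Step 2 a subsequence converges to a
periodic solution. Suppose the infimum is positive. The limit cannot vanish on
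an interval: it would then vanish on all translates of that interval by
$-j\alpha$, and hence identically by \eqref{eq:chain}. Being monotone between
its extrema, the limit is therefore a SOPS. This contradicts Step 1.

So $M\to0$, and $m\le\alpha(e^M-1)\to0$. Any limit of $x/\mu$ is a nonzero
periodic solution of $x'=-x(t-\alpha)$ whose humps have length at least
$\alpha$. Its Fourier series shows that $\alpha=\pp$ and $P=2\pi$. Every
component thus meets the Hopf arc, and $\cS$ is connected.
\end{proof}

\section{Small Amplitudes}\label{sec:small}

\subsection{The Fourier Equations}

Regard $z=Ry$ as a function of $\theta$. It has mean zero and solves
$z'=-(R+z)\,z(\cdot-\omega)$. Translate it so that its first Fourier
coefficient $z_1$ is positive. Put $\lambda=3z_1^2$, and let $q_k=z_k$ for even
$k$ and $q_k=z_k/\sqrt\lambda$ for odd $k$. Then $q_0=0$, $q_{-k}=\bar q_k$,
$q_1=h:=3^{-1/2}$, and
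\begin{equation}\label{eq:unsym}
(ik+Re^{-ik\omega})\,q_k=-\sum_{j+l=k}e^{-ij\omega}\lambda_{jl}\,q_jq_l ,
\end{equation}
where $\lambda_{jl}=\lambda$ if $j$ and $l$ are both odd, and $\lambda_{jl}=1$
otherwise. Define
\[
c_n=\cos\tfrac{n\omega}2,\qquad D_k=-ike^{ik\omega/2}-Re^{-ik\omega/2},\qquad
\beta=\frac{3|q_2|^2}{\lambda},\qquad T=\frac{\bar q_2q_3}{h}.
\]
After multiplication by $-e^{ik\omega/2}$, the equations for $0\le k\le5$ read
\begin{align}
0&=c_2+c_4\beta+r_0,\tag{E0}\\
D_1&=2c_3q_2+2c_5T+r_1/h,\tag{E1}\\
D_2q_2&=\lambda(h^2+2c_4hq_3)+r_2,\tag{E2}\\
D_3q_3&=2c_1hq_2+r_3,\tag{E3}\\
D_4q_4&=q_2^2+2\lambda h(c_2q_3+c_6q_5)+r_4,\tag{E4}\\
D_5q_5&=2c_3hq_4+2c_1q_2q_3+r_5.\tag{E5}
\end{align}
Here, with $(j_1,\dots,j_5)=(3,2,1,2,1)$,
\[
r_0=\frac3\lambda\sum_{j\ge3}c_{2j}\lambda_{jj}|q_j|^2,\qquad
r_k=2\sum_{j\ge j_k}c_{2j+k}\lambda_{j,j+k}\,\bar q_jq_{j+k}.
\]

Write $\omega=\pp-\eta$. We will show that, until $\lambda$ reaches $1$,
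\begin{equation}\label{eq:box}
0\le\eta\le.085,\quad \alpha\ge\pp,\quad R\le1.25,\quad
|q_k|\le\lambda a_k\ \ (2\le k\le5),\quad \sum_{k\ge6}|D_kq_k|\le.027\lambda ,
\end{equation}
where $(a_2,a_3,a_4,a_5)=(.165,\,.038,\,.0085,\,.0055)$.

We first record some consequences of \eqref{eq:box} when $\lambda\le1$. We have
$R\ge1$. The numbers $c_3,c_4,c_5$ are negative, and
\[
c_1\le.737,\quad c_2\le.085,\quad .611\le|c_3|\le2^{-1/2}\le|c_5|\le.841,\quad
|c_6|\le.253,\quad |c_7|\le.708 .
\]
From $|D_k|^2=k^2+R^2-2kR\sin k\omega$ we get
\[
2.079\le|D_2|\le2.36,\quad |D_3|\ge3.975,\quad |D_4|\ge4.12,\quad
|D_5|\ge3.75,\quad |D_6|\ge5.4,
\]
and $|D_k|\ge\max(7,k/1.17)$ for $k\ge7$. Hence
\[
\sum_{k\ge6}|q_k|\le.005\lambda,\qquad \sum_{k\ge6}k|q_k|\le.032\lambda,\qquad
\sum_{k\ge1}|q_k|\le.8,\qquad \beta\le.0817,\qquad |T|\le.0109 .
\]
To estimate $r_k$, we take the terms with both indices at most $5$ one by one.
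In the remaining sum we bound the factor of lower index by its largest value.
This gives
\[
|r_0|\le.0015,\quad |r_1|\le.0007,\quad |r_2|\le.0013\lambda^2,\quad
|r_3|\le.01\lambda,\quad |r_4|\le.0017\lambda,\quad |r_5|\le.0041\lambda .
\]

\subsection{Excluding Folds}

\begin{lemma}\label{lem:nofold}
If $\lambda\le1$ and \eqref{eq:box} holds, then $d\alpha/dM\ne0$.
\end{lemma}

\begin{proof}
Suppose $\dot\alpha=0$, so that $\dot R=-R\dot\omega/\omega$. Put
$(b_2,b_3,b_4,b_5)=(2.35,\,.73,\,.36,\,.34)$. Rescale the tangent vector so that
\begin{equation}\label{eq:var}
|\dot\omega|\le1,\qquad |\dot\lambda|\le25,\qquad |\dot q_k|\le b_k\ \ (2\le k\le5),
\qquad\sum_{k\ge6}|D_k\dot q_k|\le3,
\end{equation}
with equality in at least one place.

\emph{Step 1: equality holds for $\dot\omega$.} We have
$\sum_{k\ge6}|\dot q_k|\le.56$, $|\dot T|\le.364$ and $|\dot c_n|\le n/2$. Also
$|\dot D_k|\le k^2/2+R(k^2/4+\omega^{-2})^{1/2}$, which is at most $1.55$,
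$3.51$, $6.56$, $10.7$, $15.8$ for $k=1,\dots,5$. Write $p_{jl}=a_jb_l+a_lb_j$
and note that $.56+.032=.592$. The product rule, with the same splitting as
before, gives
\begin{align*}
|\dot r_0|&\le3\big(.253p_{33}+p_{44}+p_{55}+3a_3^2+29a_4^2+5a_5^2+.005(1.12+.125+.032)\big)\le.111,\\
|\dot r_1|&\le2\big(.708p_{34}+3.5a_3a_4+p_{45}+4.5a_4a_5+.592a_5+.005\cdot.56\big)\le.053,\\
|\dot r_2|&\le2\big(.253p_{24}+3a_2a_4+p_{35}+29a_3a_5+.592a_4+.005(.56+25a_5)\big)\le.112,\\
|\dot r_3|&\le2\big(.841hb_4+2.5ha_4+.708p_{25}+3.5a_2a_5+.592a_3+.005b_3\big)\le.531,\\
|\dot r_4|&\le2\big(.592a_2+.005(b_2+25a_3)\big)\le.23,\\
|\dot r_5|&\le2\big((.708\cdot.56+.032)h+.005b_2\big)\le.52 .
\end{align*}
Differentiating (E1)--(E5), we obtain
\begin{align*}
1.222|\dot q_2|&\le1.55+3a_2+5|T|+1.682|\dot T|+.092\le2.81,\\
.2894|\dot\lambda|&\le2.36b_2+3.51a_2+2h(b_3+2a_3)+.112\le7.17,\\
3.975|\dot q_3|&\le6.56a_3+h(1.474b_2+a_2)+.531\le2.88,\\
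4.12|\dot q_4|&\le10.7a_4+p_{22}+50h(.085a_3+.253a_5)\\
&\qquad+2h(.085b_3+.253b_5+a_3+3a_5)+.23\le1.47,\\
3.75|\dot q_5|&\le15.8a_5+h(1.416b_4+3a_4)+1.474p_{23}+a_2a_3+.52\le1.24 .
\end{align*}
So the corresponding five inequalities in \eqref{eq:var} are strict.

For $k\ge6$ we use \eqref{eq:unsym}. In $\sum_{j+l\ge6}|q_jq_l|$, the pairs with
$j,l\le5$ and the remaining pairs contribute respectively at most
\begin{equation}\label{eq:tail}
2ha_5+2a_2(a_4+a_5)+(a_3+a_4+a_5)^2\le.0137
\quad\text{and}\quad
\frac47\sum_{l\ge1}|q_l|\sum_{j\ge6}|D_jq_j|\le.0124 .
\end{equation}
The second bound uses that if the larger index is $6$, the other is not
negative. Now differentiate \eqref{eq:unsym} and sum over $k\ge6$. Listing the
terms in $\dot q$, $\dot\lambda$ and $\dot\omega$ in this order, the first class
of pairs contributes at most $.839+.207+.069$, and the second at most
$\frac47(.8\cdot3+4.34\cdot.027)+.31+.063$. The coefficient on the left
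contributes at most $1.26\sum_{k\ge6}k|q_k|\le.041$. The total is less than
$3$. Hence $|\dot\omega|=1$, and we may take $\dot\eta=1$, $\dot R=R/\omega$.

\emph{Step 2: a real identity.} Multiplying (E2) by $3\bar q_2/\lambda$ gives
$D_2\beta=\bar q_2+2c_4T+\varepsilon$, where
$\varepsilon=3\bar q_2r_2/\lambda$ satisfies $|\varepsilon|\le.00065$ and
$|\dot\varepsilon|\le.081$. Add $2c_3$ times this equation to (E1) and take
imaginary parts. The terms linear in $q_2$ cancel. With
$I=\im D_2=R\cos\eta-2\sin\eta$ we find
\begin{equation}\label{eq:key}
R\sin\tfrac\omega2-\cos\tfrac\omega2+2c_3I\beta
=\im\big[\,2(c_5+2c_3c_4)T+r_1/h+2c_3\varepsilon\,\big].
\end{equation}
Put $C=2|c_3|\ge1.222$. The factor $2(c_5+2c_3c_4)=2(c_1+c_5+c_7)$ lies in
$[0,C]$, and its variation has modulus at most $13$. So the variation of the
right side of \eqref{eq:key} has modulus at most
\[
C(.364+.081)+13\cdot.0109+.092+.002\le.445C+.236 .
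\]
On the left, the first two terms have variation
$\frac R\omega\sin\frac\omega2-\frac R2\cos\frac\omega2-\frac12\sin\frac\omega2\le-.21$.
Equation (E0) says $\beta\cos2\eta=\sin\eta+r_0$, so
$\dot\beta\ge\cos\eta-.111\ge.885$. Also $2\dot c_3\le2.38$ and
$\dot I\ge-1.45$. Finally $R\ge\pi/(2\omega)$ gives $I\ge.88$. The variation of
the left side is therefore at most $-.21-C(.885I-.119)+.195I$. Comparing the
two sides,
\[
C(.885I-.564)-.195I\le.026 .
\]
For $C\ge1.222$ and $I\ge.88$ the left side exceeds $.09$, a contradiction.
\end{proof}

From now on let $F(s)=e^s-1-s$.

\begin{proposition}\label{prop:small}
We have $d\alpha/dM>0$ up to and including the first point of the branch, if
any, at which $\lambda=1$. At that point
\[
M+m\ge2.25,\qquad y_*\ge.8,\qquad \alpha F(M)>M^2 .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: the start of the branch.} As $M\to0$, equation \eqref{eq:X} gives
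$\sum_{k\ge2}k|z_k|=O\big((\sum|z_k|)^2\big)$. So $z_1\ne0$, and substituting
back in \eqref{eq:unsym} gives $\sum_{k\ge n}k|z_k|=O(z_1^n)$ for $n=2,3,4$.
Equations (E1)--(E3) now yield
\[
|q_2|/\lambda\to.149\ldots,\qquad |q_3|/\lambda\to.030\ldots,\qquad
Re^{i\eta}-1\sim(3+i)\lambda/15 .
\]
Thus $\alpha-\pp\sim(3\pi-2)\lambda/30$, and \eqref{eq:box} holds strictly for
small $M$.

\emph{Step 2: the bounds persist.} Suppose \eqref{eq:box} and $\lambda\le1$
hold up to and including some point. There $\lambda>0$, since $z\not\equiv0$.
By Lemma \ref{lem:nofold}, $d\alpha/dM>0$ so far, and so $\alpha>\pp$. We show
that the other inequalities are strict as well.

Eliminating $q_3$ from (E2) by (E3) gives
\[
\big(D_2+4\lambda h^2c_1|c_4|/D_3\big)q_2=\lambda h^2+2\lambda c_4hr_3/D_3+r_2 .
\]
Since $\re(D_2D_3)=(R^2-6)c_5-R\sin\frac\omega2>0$, the bracket has modulus at
least $|D_2|$. So $|q_2|\le.338\lambda/|D_2|<\lambda a_2$. Equations (E3)--(E5)
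give
\[
3.975|q_3|\le.1505\lambda,\qquad 4.12|q_4|\le.0343\lambda,\qquad
3.75|q_5|\le.0203\lambda ,
\]
and the estimate \eqref{eq:tail} gives $\sum_{k\ge6}|D_kq_k|\le.0261\lambda$.
These are all strict improvements.

If $R=1.25$, then $|D_2|\ge2.17$ and $|q_2|\le.156$, so (E1) gives the
contradiction $R-1\le|D_1|\le.241$. Equation (E0) gives $\sin\eta\le.0832$, so
$\eta<.085$. If $\eta=0$, then $c_6=0$ and $\beta=r_0\le.0004\lambda$. This is
impossible, since (E2) gives $|q_2|\ge.12\lambda$. By continuity, \eqref{eq:box}
holds until $\lambda=1$.

\emph{Step 3: the point $\lambda=1$.} Here $z_k=q_k$ and $|X_k|=|q_k|/k$.
Comparing $X(\theta)$ with $X(\theta+\pi)$ gives
$M+m\ge4(h-a_3/3-a_5/5-.005/7)>2.25$.

Next, $\re(1/D_2)\ge.339$, so (E2) gives $\re q_2\ge.09$. Since
$|z-2h\cos\theta-2\re(q_2e^{2i\theta})|\le.114$, we have $z(0)\ge1.22$,
$z>1$ on $[-.18,.18]$, and $z(\pp)<0$. So the downward zero $\theta_a$ of $z$
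lies in $(.18,\pp)$, and $Ry_*=z(\theta_a-\omega)$. If $\theta_a\ge1.4$, then
$|\theta_a-\omega|\le.18$ and $Ry_*>1$. Otherwise
\[
Ry_*=z(\theta_a)+z(\theta_a-\omega)
\ge2h(\cos\theta_a+\sin\theta_a)-4\sum_{k\ge2}|c_kq_k|\ge1.33-.24>1 .
\]
In both cases $y_*\ge.8$.

If $R\le1.15$, then $M\ge\log(1+1.22/R)\ge.72$ and $\alpha\ge\pp$. Otherwise
$\alpha\ge1.7$ and $M\ge\log1.8\ge.58$. In both cases
$\alpha F(M)/M^2\ge\alpha(\frac12+\frac M6+\frac{M^2}{24})>1$.
\end{proof}

\section{Large Amplitudes}\label{sec:large}

In addition to $F$ we use the functions
\[
g(s)=F(-s),\quad Y(s)=1-e^{-s},\quad K(s)=\frac s{Y(s)},\quad
\kappa(s)=K(-s)=\frac{s}{e^s-1},\quad \gamma=1-\kappa .
\]
The function $K$ is increasing, convex and log-concave, with $K-\kappa=s$ and
$K'/K=\gamma/s$. Hence $\gamma$ is increasing and concave. Taking tangent lines
at $1.43$ gives, for $\delta=m-1.43\ge0$,
\begin{equation}\label{eq:tangent}
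K(m)\ge1.8798+.723\delta,\qquad \gamma(m)\le.5502+.277\delta,\qquad
\kappa(m)\le.45e^{-.615\delta}.
\end{equation}
We abbreviate $Y_m=Y(m)$.

\subsection{The Shape of a Solution}

\begin{lemma}\label{lem:Mm}
Every SOPS satisfies
\begin{equation}\label{eq:Mm}
(M+m)\sqrt{Y_m}\ \ge\ H(M):=\tfrac{4\sqrt2}3M^{3/2}
\big(1+\tfrac25M+\tfrac4{35}M^2+\tfrac8{315}M^3\big).
\end{equation}
Consequently:
\begin{enumerate}[(i)]
\item If $M+m\ge2.25$, then $m\ge1.43$.
\item If $m\ge1.43$, then $M\le.815+.38\delta$.
\item If $M\ge1.6$, then $m\ge3.85M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $x'\le Y_m$ and $x(0)=0$, one integration of \eqref{eq:x} gives, for $t\ge0$,
\[
x(\alpha+t)\ge M-F(Y_mt)/Y_m,\qquad x(\alpha-t)\ge M-g(Y_mt)/Y_m .
\]
If $F(s)=g(s')$ with $s,s'>0$ and $L=s+s'$, then $e^s=K(L)$. Thus
$F(s)=K(L)-1-\log K(L)\le L^2/8$. (This is Hoeffding's estimate. The derivative
$(K-1)\gamma/L$ is at most $L/4$ because $(K-1)+\gamma=L$.) So for $0<r<M$, the
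part of the positive hump where $x>r$ has length at least
$\sqrt{8(M-r)/Y_m}$. Hence
$M+m=\int_0^ay\ge\int_0^Me^r\sqrt{8(M-r)/Y_m}\,dr$, and expanding $e^r$ gives
\eqref{eq:Mm}.

The ratio $H(M)/(M+m)$ increases with $M$. At $(M,m)=(.815,1.43)$ inequality
\eqref{eq:Mm} fails, its sides being $1.958\ldots$ and $1.964\ldots$. This
proves (i). Now replace this pair by $(.815s^{2/3},1.43s)$ with $s\ge1$. The
left side grows by a factor of at most $s^{1.225}$, because
$mY'(m)/Y(m)=\kappa(m)\le.45$. The right side grows by a factor of at least
$s^{1.24}$, because $MH'/H\ge1.86$. So $M\le.815(m/1.43)^{2/3}$, which implies
(ii). Finally $H(1.6)/1.6>4.85$ gives (iii).
\end{proof}

In the rest of this section we assume
\begin{equation}\label{eq:large}
m\ge1.43,\qquad y_*\ge.8,\qquad \alpha F(M)>M^2 .
\end{equation}
For $0\le t\le\alpha$ we describe the negative hump by
\[
\xi(t)=-x(a+t),\qquad \zeta(t)=-x(a+\alpha+t),\qquad \rho=m-\xi,\qquad
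\Delta=m-\zeta=\int_0^tY(\xi),
\]
and we put $\zeta_*=\zeta(\alpha)$.

\begin{lemma}\label{lem:shape}
We have $a\le2\alpha<P-a$ and $\zeta_*\ge m-1-M$, and $x$ is concave on
$[0,\alpha]$. If $M\le1.6$, then $\Delta\le(1-\frac1{3m})\xi$.
\end{lemma}

\begin{proof}
Since $u\le Y_m$, we have $\int_{a+\alpha}^P|y|\ge g(m)/Y_m=K(m)-1$. By
\eqref{eq:tangent} and Lemma \ref{lem:Mm},
\begin{equation}\label{eq:gap}
K(m)-1-M\ge.0648+.343\delta>0 .
\end{equation}
As $M=\int_{P-\alpha}^P|y|$, this forces $P-a>2\alpha$. So $y$ increases on
$[-\alpha,0]$, and $x$ is concave on $[0,\alpha]$. Then
$\int_0^\alpha y\ge\alpha F(M)/M>M=\int_0^{a-\alpha}y$, which gives
$a\le2\alpha$. Also
\begin{equation}\label{eq:zeta}
M+\zeta_*=\int_{a+\alpha}^P|y|
=K(m)-1+\int_{a+\alpha}^P|y|\Big(1-\frac u{Y_m}\Big),
\end{equation}
so $\zeta_*\ge m-1-M$.

Let $M\le1.6$. The speed $\xi'(t)=y(a-\alpha+t)$ rises from $y_*$ to $e^M-1$
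and then falls. The ratio $\Delta/g(\xi)$ is the mean of $1/\xi'$ over $[0,t]$
with respect to $dg(\xi)$. Once this mean exceeds $1/y_*$, it keeps increasing.
So at each $t$,
\[
\text{either}\quad\Delta\le(m-\zeta_*)\frac{g(\xi)}{g(m)}\le\Big(1-\frac{\zeta_*}m\Big)\xi,
\qquad\text{or}\quad\Delta\le1.25\,g(\xi).
\]
In the second case $\xi-\Delta\ge\xi/(3m)$. For $\xi\le3$ this holds because
$\xi-1.25g(\xi)$ is concave, vanishes at $0$, and exceeds $\frac13$ at $1.43$
and at $3$. For $\xi\ge3$ it holds because $\Delta\le M+1\le2.6$.

It remains to show that $\zeta_*\ge\frac13$. In both cases $\Delta\le\xi$, that
is, $\zeta\ge\rho$. Using $dt\ge d\xi/(e^M-1)$, the last integral in
\eqref{eq:zeta} is at least $J/(e^M-1)$, where
\[
J=\int_0^mY(m-\xi)\Big(1-\frac{Y(\xi)}{Y_m}\Big)d\xi=1+e^{-m}-2\kappa(m).
\]
The integral increases with $m$, so $J\ge.3395$. By Lemma \ref{lem:Mm}(ii) and
convexity, $J/(e^M-1)\ge.2696-.184\delta$. Adding \eqref{eq:gap} gives
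$\zeta_*>\frac13$.
\end{proof}

\subsection{Excluding Folds}

\begin{proposition}\label{prop:large}
If \eqref{eq:large} holds, then $d\alpha/dM\ne0$.
\end{proposition}

\begin{proof}
Suppose $\dot\alpha=0$ and $\dot M=1$. Then $v_1(t)=v_0(t-\alpha)$, so $v=v_0$
solves $v'(t)=-(Nv)(t-\alpha)$, and $v(t+P)-v(t)$ is a constant multiple of $u$.
Whenever $u(s)\ne0$, let $v^s=v-\frac{v(s)}{u(s)}u$. This solves the same
equation and vanishes at $s$. Put $\varphi=y/N=Y(x)$, and for each zero $s$ of
$x$ define
\[
k_s=\sup_{(s-\alpha,\,s)}v^s/\varphi .
\]
These numbers are finite and $k_P=k_0$. We show that $k_P<k_0$.

\emph{Step 1: crossing a hump.} Let a hump of sign $\sigma$ start at $s$. For
$0\le t\le\alpha$ put $V(t)=\sigma v^s(s+t)$ and $f(t)=|x(s+t)|$, and evaluate
$N$ at $s+t$. The variational equation can be written as
$(v^s)'=u\cdot(v^s/\varphi)(\cdot-\alpha)$, so
\begin{equation}\label{eq:V}
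V(0)=0,\qquad V'\le k_sf' .
\end{equation}
In particular $1=v^0(\alpha)\le k_0M$, so $k_0>0$. For
$0\le t\le\ell\le\alpha$, with $\nu=y(s+t)/y(s+\ell)$, one more integration
gives
\begin{equation}\label{eq:cross}
\sigma v^{s+\alpha+\ell}(s+\alpha+t)
=(1-\nu)\Big(V(\alpha)-\int_0^tNV\Big)+\nu\int_t^\ell NV .
\end{equation}
View the right side as a linear functional of $V'$. Its kernel is nonnegative
on $(t,\alpha)$. On $(0,t)$ the kernel is at least
\[
(1-\nu)\Big(1-\int_0^tN\Big)+\nu\int_t^\ell N
=(1-\nu)\big(1-|y(s+t)|\,(A_0-A_1)\big),
\]
where $A_0$ and $A_1$ are the means of $1/f'$ with respect to $d|y|$ over
$(0,t)$ and $(t,\ell)$. So if $|y(s+t)|(A_0-A_1)\le1$ and $k\ge k_s$, replacing
$V$ by $kf$ gives an upper bound for \eqref{eq:cross}.

\emph{Step 2: the positive hump.} Take $s=0$ and $\ell=a-\alpha$. Concavity
gives $A_0\le A_1$. Write $x_0=x(\alpha+t)$ and $x_1=x(t)$, so that
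$x_0=M-\int_0^ty=\int_t^\ell y$. Since $Nx=K(x)y$, Step 1 gives
\[
v^a(\alpha+t)\le k_0x_0\big(1-\nu+\nu K(x(\ell))\big)\le k_0x_0K(x_1).
\]
The last inequality holds because $K(x)=\int_0^1\frac{1+y}{1+ry}\,dr$ is
concave in $y$. Thus $v^a/\varphi\le k_0K(x_0)K(x_1)$ on $(\alpha,a)$.

For $\ell\le t\le\alpha$ we have
$v^a(t)=V(t)+\frac{u(t)}{y_*}\big(V(\alpha)-\int_0^\ell NV\big)$. This also has
a nonnegative kernel in $V'$, since $\int_0^\ell N\le y_*/u(t)$ by concavity.
Hence $v^a\le k_0x\le k_0K(M)\varphi$ there.

Next, $M-x_0=\int_0^ty\ge F(x_1)/Y_m$. So $x_0+x_1\le M+c$, where
\[
c=\max_r\big(r-F(r)/Y_m\big)=(1+1/Y_m)\log(1+Y_m)-1\le\min(.4,\ .31+.12\delta).
\]
By log-concavity of $K$, we conclude that $k_a\le k:=\Phi k_0$ with
$\Phi=K\big(\frac{M+c}2\big)^2$. Since $K(.5625)^2<1.71$ and $K'/K\le\frac12$
on $[0,\infty)$, Lemma \ref{lem:Mm}(ii) gives
\begin{equation}\label{eq:Phi}
\Phi\le1.71e^{\delta/4},\qquad \Phi\le e^{M/2+.2}.
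\end{equation}

\emph{Step 3: the negative hump.} Let $\Lambda k$ be the maximum of
$v^P/\varphi$ on $[a+\alpha,P]$, the ratio being extended continuously to $P$.
Then $0<k_P\le\Lambda\Phi k_0$, so it suffices to prove $\Lambda\Phi<1$.

On $[a+2\alpha,P)$ we have $(v^P)'\le\Lambda ku$, and hence
$-v^P\le\Lambda k|x|<\Lambda k|\varphi|$. At $P$ the ratio has the same value
as at $P-\alpha$. So the maximum is attained at some $a+\alpha+t$ with
$0\le t<\alpha$. Fix this $t$. With $\nu=Y(\xi)/Y_m$, at this point
$v^P=v^{a+2\alpha}+\nu v^P(a+2\alpha)$, so
\begin{equation}\label{eq:max}
\Lambda k(e^\zeta-1)\le-v^{a+2\alpha}(a+\alpha+t)+\nu\Lambda k\zeta_* .
\end{equation}
We estimate the first term by \eqref{eq:cross} with $s=a$, $\ell=\alpha$ and
$f=\xi$, noting that $N\xi\,dt=\kappa(\xi)\,d\Delta$.

Suppose $M\ge1.6$. Since $W>0$, the ratio $v/u$ increases on
$(\alpha,a+\alpha)$, so $V\ge0$. Then \eqref{eq:cross} is at most $km$, and
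\eqref{eq:max} gives $\Lambda\le m/F(\zeta_*)$. By Lemmas \ref{lem:Mm} and
\ref{lem:shape}, $m\ge6.16$, $M\le.26m$ and $\zeta_*\ge.74m-1\ge3.5$. Hence
$F(\zeta_*)\ge.86e^{\zeta_*}$, and $\Lambda\Phi\le me^{1.2-.61m}/.86<1$.

\emph{Step 4: the case $M\le1.6$.} The speed $\xi'$ rises from $y_*$ and then
falls, so $A_0\le\max(1.25,A_1)$. Also $A_1\ge1/(e^M-1)>.25$. Thus
$A_0-A_1\le1$, and Step 1 applies. Since $\kappa$ is decreasing,
\eqref{eq:cross} is at most
$k\big[(1-\nu)(m-\kappa(\xi)\Delta)+\nu\kappa(\xi)(\zeta-\zeta_*)\big]$.
By \eqref{eq:max},
\begin{equation}\label{eq:main}
\Lambda(e^\zeta-1)\le(1-\nu)\big(m-\kappa(\xi)\Delta\big)
+\nu\zeta\max\big(\kappa(\xi),\Lambda\big).
\end{equation}
Write $\Lambda=(1+E)\kappa(m)$. We claim that
\begin{equation}\label{eq:E}
1+E\le1.29+.47\delta+.0859\delta^2+.0104\delta^3\le1.29e^{.365\delta}.
\end{equation}
With \eqref{eq:tangent} and \eqref{eq:Phi} this gives
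$\Lambda\Phi\le1.29\cdot.45\cdot1.71<1$, as required. To prove \eqref{eq:E} we
may assume $E>0$. We use the identities
\[
(1-\nu)m=\kappa(m)(e^\rho-1),\qquad \nu\kappa(\xi)=\kappa(m)\,e^\rho\xi/m .
\]

First suppose $\Lambda\le\kappa(\xi)$. Put $d=\zeta-\rho=\xi-\Delta$. Divide
\eqref{eq:main} by $\kappa(m)e^\rho$ and use $e^d-e^{-\rho}\ge d+Y(\rho)$. This
gives
\[
E\big(d+Y(\rho)\big)\le\frac\Delta m\big(\rho-Y(\rho)\kappa(\xi)\big)
\le\gamma(m)\frac{\Delta\rho}m ,
\]
where the last step is the log-concavity inequality
$K(-\xi)\ge K(-m)K(\rho)$. By Lemma \ref{lem:shape}, $d\ge\xi/(3m)$, and by
concavity $Y(\rho)\ge Y_m\rho/m$. Hence
$E\big(\frac1{3\rho}+\frac{Y_m}\xi\big)\le\gamma(m)\big(1-\frac1{3m}\big)$.
Since $\xi+\rho=m$, the Cauchy--Schwarz inequality and \eqref{eq:tangent} give
\[
E\le\frac{\gamma(m)(m-\frac13)}{(3^{-1/2}+\sqrt{Y_m})^2}
\le.29+.407\delta+.132\delta^2 .
\]
This implies \eqref{eq:E}, because $.063-.0461\delta+.0104\delta^2>0$.

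Now suppose $\Lambda>\kappa(\xi)$. Subtracting $\Lambda\zeta$ from
\eqref{eq:main} gives $\Lambda F(\zeta)\le(1-\nu)m\gamma(\xi)$, so
$(1+E)F(\zeta)\le\gamma(m)(e^\rho-1)$. Moreover $e^\rho-1\le2.2F(\zeta)$. For
$\zeta\ge1.2$ this follows from $\rho\le\zeta$ and
$F(\zeta)=\gamma(\zeta)(e^\zeta-1)$. For $\zeta\le1.2$ we have $\rho\le1.2$, and
Lemma \ref{lem:shape} gives $\zeta\ge\frac13+.766\rho$. Expanding in powers of
$\rho$,
\[
2.2F(\tfrac13+.766\rho)-(e^\rho-1)\ge.137-.334\rho+.4\rho^2>0 ,
\]
since the cubic term exceeds $.06\rho^3$ and the later terms total at least
$-.02\rho^3$. Therefore $1+E\le2.2\gamma(m)\le1.22+.61\delta$. This implies
\eqref{eq:E}, because $.07-.14\delta+.0859\delta^2>0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:branch} and \ref{thm:Jones}]
By Proposition \ref{prop:branch}, only the inequality $d\alpha/dM>0$ in Theorem
\ref{thm:branch} remains to be proved. Suppose it fails, and consider the first
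point where $d\alpha/dM=0$. By Proposition \ref{prop:small}, this point comes
after the first point with $\lambda=1$. There \eqref{eq:large} holds, by the
same proposition and Lemma \ref{lem:Mm}(i). Between the two points $m$, $y_*$,
$\alpha$ and $F(M)/M^2$ all increase, so \eqref{eq:large} persists. This
contradicts Proposition \ref{prop:large} and proves Theorem \ref{thm:branch}.

It follows that each $\alpha$ has at most one SOPS up to time translation. For
$\alpha>\pp$ there is at least one by \cite{Jones}.
\end{proof}

\section{Future Work}

Lemma \ref{lem:W} uses only the monotonicity of the feedback, while Sections
\ref{sec:small} and \ref{sec:large} rely on its exponential form. It would be
interesting to find a condition on the nonlinearity that excludes folds at all
amplitudes by a single argument. We have also not addressed the conjecture in
\cite{Jaq} that the period of the SOPS of \eqref{eq:Wright} increases with
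$\alpha$. By Theorem \ref{thm:branch}, it amounts to the statement that
$\omega$ decreases with $M$.

\end{document}
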